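\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Oriented percolation with temporal disorder\\ survives at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In oriented bond percolation on the square lattice, declare each time layer weak with probability $\delta$. Edges are open with probability $q$ in weak layers and with probability $p>p_c$ elsewhere. Series expansions and renormalization group arguments have predicted a continuous phase transition for such temporal disorder. We prove that for every $p>p_c$ and all small $q$ the transition in $\delta$ is discontinuous. At the critical point the origin percolates with nearly the same probability as without disorder, and its cluster spreads linearly. We also show that the critical density has order $q/\log(1/q)$. The proof carries the multi-scale method of Basu and Sly down to the marginal tail exponent.
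\end{abstract}

\section{Introduction}
The contact process and oriented percolation die out at their critical points~\cite{BG}. This remains true for a contact process in which the rates at different sites fluctuate independently in time~\cite{SW}. Much less is known when all sites feel the same fluctuation, as a population feels good and bad years. This is called temporal disorder. We study the question of whether the critical process then dies out.

The sites at time $t\in\{0,1,2,\dots\}$ are the points of $\Z+t/2$, and edges lead from $(x,t)$ to $(x\pm\frac12,t+1)$. The edges between two consecutive times form a \emph{layer}. Each layer is independently \emph{weak} with probability $\delta$ and \emph{normal} otherwise. Given this environment, edges are open independently, with probability $p$ in normal layers and $q<p$ in weak ones. We assume $p>p_c$, the critical value of the homogeneous model. Let $\theta(\delta)$ be the probability, averaged over the environment, that an infinite open path starts at the origin. Put
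\[
\theta_0=\theta(0)>0,\qquad \delta_c=\sup\{\delta:\theta(\delta)>0\},
\]
and let $v\in(0,\frac12]$ be the edge speed of the homogeneous model with parameter $p$.

\begin{maintheorem}\label{t:main}
For every $p\in(p_c,1]$ and $\eps>0$ there is $q_0>0$ such that, for $0<q\le q_0$, we have $0<\delta_c<1$ and
\[
\theta(\delta_c)\ge\theta_0-\eps .
\]
Moreover, at $\delta=\delta_c$, with probability at least $\theta_0-\eps$ the cluster of the origin contains sites on both sides of $0$ at distance at least $(v-\eps)t$, for all large times $t$.
\end{maintheorem}

Thus $\theta$ stays close to its undisturbed value up to and including $\delta_c$, and then falls to zero.

The model, in its site version, is the one studied by Kesten, Sidoravicius and Vares~\cite{KSV}. They proved that $\delta_c>0$ for all $p>p_c$ and $q>0$. Hoffman~\cite{Hoffman} proved the existence of a percolating phase for a related unoriented model. These are multi-scale arguments that operate well inside the percolating phase, and we know of no rigorous result on the critical point itself.

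In physics the question goes back to Kinzel~\cite{Kinzel}, who argued that temporal disorder changes the critical behaviour of directed percolation. Jensen's series expansions~\cite{Jensen} indicated a continuous transition with exponents depending on the disorder. Vojta and Hoyos~\cite{VH}, and Barghathi, Hoyos and Vojta~\cite{BHV}, developed a strong-noise renormalization group for this universality class and tested it on the contact process. They obtained a flow of Kosterlitz--Thouless type and predicted that the critical survival probability tends to zero logarithmically in time. Theorem~\ref{t:main} shows that this last prediction fails for oriented percolation with strong disorder. The jump resembles the one found by Aizenman and Newman~\cite{AN} in one-dimensional percolation with $1/|x-y|^2$ edges, although our model has only nearest-neighbour edges.

Our second result locates the transition.

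\begin{maintheorem}\label{t:order}
For every $p\in(p_c,1]$ there are $c,C>0$ such that, for all small $q>0$,
\[
\frac{c\,q}{\log(1/q)}\le\delta_c\le\frac{C\,q}{\log(1/q)} .
\]
\end{maintheorem}

Both theorems require $q$ to be small. We make no claim about $q$ close to $p$, about higher dimensions, or about the contact process.

\subsection{Proof Outline}
We use the central idea of Basu and Sly's work on Lipschitz embeddings~\cite{BS}. The environment is cut into independent blocks at a sequence of scales, with the cuts placed inside runs of good sub-blocks. A bad block is recorded through the actual probability of getting past it, with no attempt to describe its structure, and the law of this probability is estimated recursively. In~\cite{BS} that law has a power tail with a large exponent, so polynomial losses are affordable. At our critical point the relevant exponent is the marginal value $1$, and the leading terms of the recursion must be correct up to a factor close to one.

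Suppose that a bad stretch of time is crossed about once in every $z$ sites. A survivor of such a stretch covers a width $2vs$ after a further time $s$. Hence two deep stretches at distance $s$ act as one with
\[
z\approx z_1z_2/(2vs).
\]
At time scale $e^t$, weight each stretch by $z$ and let $y_t$ be the resulting intensity of $x=\log z-t$. After normalization, the merging rule suggests
\[
\partial_t y=\partial_x y+\tfrac12\,y*y ,\qquad x>0.
\]
This is the equation of Derrida and Retaux~\cite{DR}, whose critical manifold is $\int xy=1$; see also~\cite{CEGM}. A comparable real-time renormalization is the basis of~\cite{VH}. The equation serves only as a guide, since errors are amplified along its critical manifold.

We argue as follows. If $\theta(\delta)>0$, then $\int xy$ is bounded at every scale, because otherwise chains of bad stretches kill the cluster. An approximate version of the equation improves this bound to nearly $1$. A second functional, adapted from the work of Chen, Derrida, Hu, Lifshits and Shi~\cite{CDHLS} on the Derrida--Retaux model, then forces the total mass $\int y$ to halve again and again. It follows that the probabilities of bad blocks have a small sum over all scales. So $\theta(\delta)>0$ implies $\theta(\delta)\ge\theta_0-\eps$, and semicontinuity carries this to $\delta_c$.

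\subsubsection{Parameters}
Fix $p$. We choose, in this order, a small $\eps$; a small multiple $\eta$ of $\eps v$; the constant $\eps_1$ of Lemma~\ref{l:block}; large integers $b$ and $N$; a small $\gamma_0$; and finally $q_0$. The scales are
\[
L_n=2\big\lceil(\log(n+N))^{40}\big\rceil,\qquad \ell_0=1,\qquad \ell_{n+1}=L_n\ell_n,\qquad \tau_n=\log L_n .
\]
Constants $c,C$ may depend on $p,\eps,b$, but not on $N,\gamma_0,q,\delta,n$. The constants in $O(\eps)$ and $O(\eta)$ are absolute. At level $n$, $\tO(X)$ denotes a quantity bounded in absolute value by $CL_n^C X$.

\subsection{Organization of the paper}
Section~\ref{s:prelim} defines the blocks. Section~\ref{s:rec} states the recursive theorem and deduces Theorems~\ref{t:main} and~\ref{t:order}. Section~\ref{s:good} shows that clusters spread through good blocks at almost full speed, and Section~\ref{s:merge} proves the merging rule. Section~\ref{s:step} derives the estimates for one level, and Section~\ref{s:proof} proves the recursive theorem. Section~\ref{s:ext} proves the extinction criterion.

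\section{Preliminaries}\label{s:prelim}
\subsection{Definitions}
A \emph{word} $w$ is a finite sequence of $|w|$ layers, each normal or weak. A \emph{sub-word} consists of consecutive layers. A \emph{path through $w$} is an open path from the bottom to the top of the corresponding slab. Reversing $w$ amounts to reversing the paths. Two paths that exchange their left-to-right order must meet.

Let $R_t$ be the rightmost site at time $t$ that is reached from $(-\infty,0]\times\{0\}$. We use the following facts from~\cite{Durrett}.
\begin{enumerate}
\item[(F1)] If all layers are normal, then $\E R_t\ge vt$. For each $a>0$, the probability $\P(|R_t-vt|>at)$ decays exponentially in $t$. By monotonicity, the bound on upward deviations holds in every environment.
\item[(F2)] If all layers are normal, the probability that a set $A$ of sites at time $0$ has a finite cluster decays exponentially in $|A|$, uniformly in $A$.
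\item[(F3)] Let $R'_t$ be the leftmost site reached from $[0,\infty)\times\{0\}$. The cluster of the origin dies at the first time that $R_t<R'_t$, and until then its extreme points are $R'_t$ and $R_t$. This is a consequence of planarity and holds in every environment.
\end{enumerate}

For a word $w$ containing a weak layer, let $e^{-\psi_w(k)}$ be the probability that no path through $w$ starts in a given set of $k$ consecutive sites.

\begin{lemma}\label{l:rho}
The limit $\rho(w)=\lim_k\psi_w(k)/k$ exists and
\[
k\rho(w)\le\psi_w(k)\le(k+|w|)\rho(w).
\]
It is invariant under reversal, and $\rho(w)\le\rho(w')$ if $w'$ is a sub-word of $w$.
\end{lemma}
\begin{proof}
The FKG inequality gives $\psi_w(k+k')\le\psi_w(k)+\psi_w(k')$. Independence gives $\psi_w(k+|w|+k')\ge\psi_w(k)+\psi_w(k')$. These imply the first assertions. The others hold because a path through $w$ moves by at most $|w|/2$.
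\end{proof}

Write $\bar c$ for the word $c$ with $b$ normal layers attached at each end. Define the \emph{depth} and the \emph{size} of $c$ by
\[
z(c)=1/\rho(\bar c),\qquad u(c)=\max\{z(c),|c|\}.
\]
Here $\rho(\bar c)$ plays the part of the embedding probability in~\cite{BS}. The depth $z_0$ of a single weak layer satisfies
\begin{equation}\label{e:z0}
1/(3q)\le z_0\le C/q .
\end{equation}
Indeed, the layer alone has $\rho=-2\log(1-q)$. On the other hand, $\lceil1/q\rceil$ sites emit an open weak edge with probability at least $\frac12$, and this edge extends through $b$ normal layers on both sides with probability at least $\theta_0^2$.

\begin{definition}
A word $w$ is \emph{sound} if its first $\min\{b,|w|\}$ layers are normal and, for all $r\ge b$,
\[
\P\big(R_t<(v-\eta)t\text{ for some }t\in[r,|w|]\big)\le(\log r)^{-9}.
\]
A bottom site $x$ \emph{spreads} through $w$ if a path through $w$ starts at $x$ and, in case $|w|\ge b$, such paths end on both sides of $x$ at distance at least $(v-\eta)|w|$.
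\end{definition}

\begin{lemma}\label{l:spread}
Let $w$ be sound.
\begin{enumerate}
\item[(a)] For $b\le r\le|w|$, a given site survives $r$ steps but does not spread with probability at most $2(\log r)^{-9}$. In particular, it spreads with probability at least $\theta_0/2$.
\item[(b)] If $|w|\ge b$ and $A$ is a finite set of bottom sites, then the probability that some site of $A$ survives $b$ steps but no site of $A$ spreads is at most $\eta\theta_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (F3) and reflection symmetry. For (b), use (F2) to choose $M$ such that any $M$ sites all die out with probability at most $\eta\theta_0/2$. Take $b$ with $2M(\log b)^{-9}\le\eta\theta_0/2$. Now apply (a) to every site of $A$ if $|A|<M$, and to $M$ of its sites otherwise.
\end{proof}

\subsection{Recursive Construction of Blocks}
A level $0$ block is a single layer. It is \emph{good} if it is normal and \emph{bad} if it is weak. Suppose that the law of level $n$ blocks has been defined. Let $\pi_n$ be the probability that such a block is bad, and write $L=L_n$.

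A level $n+1$ block is a concatenation of level $n$ blocks, of which $k\ge0$ are bad. If $k=0$ it consists of $L$ good sub-blocks. If $k\ge1$ it has the pattern
\[
(\tfrac L2+j_0\text{ good})\ \text{bad}\ (j_1\text{ good})\ \text{bad}\ \cdots\ (j_{k-1}\text{ good})\ \text{bad}\ (\tfrac L2\text{ good}),\qquad 0\le j_i<L .
\]
A pattern has probability $\pi_n^k(1-\pi_n)^{L+j_0+\dots+j_{k-1}}$. Given the pattern, the sub-blocks are independent and conditioned to be good or bad as indicated. Every level $n$ block has length at least $\ell_n$.

This law arises from an i.i.d.\ sequence of level $n$ blocks whose first $L/2$ members are conditioned to be good. After those members, read on until $L$ consecutive good blocks have appeared, and cut in the middle of this run. Its second half starts the next piece, and we repeat. The pieces are i.i.d.\ level $n+1$ blocks. Induction gives the following.

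\begin{observation}\label{o:blocks}
There are decreasing events $\mathcal G_n$ with $\P(\mathcal G_n)=\prod_{k<n}(1-\pi_k)^{L_k/2}$ such that, given $\mathcal G_n$, the environment is a concatenation of i.i.d.\ level $n$ blocks. On $\mathcal G_n$ it begins with $L_k/2$ good level $k$ blocks, for each $k<n$.
\end{observation}

\subsection{Good blocks}
Each bad block has a \emph{core}, and each good block $B$ has a \emph{delay} $d(B)$. At level $0$ the core is the weak layer itself and the delay is $0$. A bad level $n$ block with core $c$ is \emph{light} if $u(c)\le L_n^{1/4}\ell_n$.

\begin{definition}
For a level $n+1$ block $B$, let $d(B)$ be the sum of the delays of its good sub-blocks, plus $L_n^{1/3}\ell_n$ if it has a bad sub-block. The block is \emph{good} if
\begin{enumerate}
\item[(i)] it has no bad sub-block, or exactly one and that one is light;
\item[(ii)] $|B|\le3\ell_{n+1}$ and $d(B)\le\eps_1\ell_{n+1}/4$.
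\end{enumerate}
Otherwise it is \emph{bad}. Its core then runs from the start of the core of its first bad sub-block to the end of the core of its last one.
\end{definition}

A block with $k=0$ satisfies (ii) automatically, so cores are well defined. The part of a bad level $n$ block outside its core has length at most $\sum_{k<n}6L_k\ell_k\le7\ell_n$. Hence, if two bad level $n$ blocks are separated by $j$ good ones, the word $g$ between their cores satisfies
\begin{equation}\label{e:gap}
(j+1)\ell_n-1\le|g|\le(3j+7)\ell_n .
\end{equation}
By \eqref{e:z0} we can take $q_0$ so small that no block of level below $N$ is light. Good blocks of level at most $N$ then contain only normal layers.

Call a word \emph{$k$-clear} if it is a sub-word of a concatenation of good level $k$ blocks. Call it \emph{$n$-clean} if it is $n$-clear and, for every $k<n$, its first $\min\{|w|,\ell_{k+1}/2\}$ layers form a $k$-clear word. Being $n$-clean \emph{from the top} is defined in the same way with the last layers.

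\begin{observation}\label{o:clean}
A run of good level $n$ blocks is $n$-clean from both ends. So is the word $g$ in \eqref{e:gap}. The two parts of a bad level $n$ block outside its core are $n$-clean from the ends adjacent to the core.
\end{observation}
\begin{proof}
Moving away from a core, one meets a run of at least $L_0/2$ good level $0$ blocks, then at least $L_1/2$ good level $1$ blocks, and so on. Any $L_k$ good level $k$ blocks form a good level $k+1$ block. So, by padding with normal layers on the side of the core and regrouping one level at a time, the runs up to level $k$ become a run of good level $k$ blocks. The first claim holds because a good block begins and ends with good sub-blocks as prescribed by its pattern.
\end{proof}

\begin{proposition}\label{p:sound}
An $n$-clean word is sound. If a word is $n$-clean from the top, its reversal is sound.
\end{proposition}
This is proved in Section~\ref{s:good}. It does not involve $\delta$.

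\section{Recursive estimates}\label{s:rec}
For a random level $n$ block, put $U_n=u(c)/\ell_n$ and $T_n=|c|/\ell_n$ if it is bad with core $c$, and $U_n=T_n=0$ if it is good. Note that $T_n\le U_n$. Define a measure on $x\ge0$ by
\[
\av{f}_n=v^{-1}\,\E\big[U_n\,f(\log_+U_n)\big],
\]
and write $\avv{f(x+x')}_n$ for the integral of $f(x+x')$ against its square. Put
\[
G_n=\av{1}_n,\qquad Q_n=\E[U_nT_n],\qquad e_n=\pi_n+Q_n,\qquad H_n=G_n+e_n .
\]
Let
\[
C_0=1+120/v,\qquad \Sigma=4\log(C_0/\eps),\qquad C_1=2\Sigma+2 .
\]
The estimates at level $m$ with parameter $\gamma\le\gamma_0$ are the following.
\begin{enumerate}
\item[I.] \emph{Mass estimate.} $G_m\le\gamma$.
\item[II.] \emph{Error estimate.} $e_m\le\gamma^{0.9}$.
\item[III.] \emph{Earlier levels.} $m\le C_1/\gamma$ and $\sum_{k<m}L_k\pi_k\le\gamma_0^{0.8}-\gamma^{0.8}$.
\end{enumerate}
They are propagated with the help of the moment condition
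\begin{equation}\tag{$\mathrm M_n$}
\E\big[U_n\log_+U_n;\ T_n\le1\big]\le120 .
\end{equation}

\begin{theorem}[Recursive Theorem]\label{t:rec}
Suppose that I--III hold at level $m$ with parameter $\gamma$. Then there is $m'>m$ such that II and III hold at level $m'$ with parameter $\gamma/2$, and
\begin{equation}\label{e:epoch}
\max_{m\le n\le m'}H_n\le2\gamma^{0.9},\qquad \sum_{m\le n<m'}(e_n+H_n^2)\le3\gamma^{0.9}.
\end{equation}
If $(\mathrm M_n)$ holds for $m<n\le m'$, then I also holds at level $m'$ with parameter $\gamma/2$.
\end{theorem}

Call level $n$ \emph{controlled} if $\sum_{k<n}L_k\pi_k\le\eps/3$ and $H_n\le L_n^{-C_*}$, where $C_*$ is a large absolute constant. By III we have $L_n=O((\log\frac1\gamma)^{40})$ for $n\le m'$ in Theorem~\ref{t:rec}. So all levels from $m$ to $m'$ are controlled once $\gamma_0$ is small.

The moment condition comes from one of the next two statements, proved in Sections~\ref{s:ext} and~\ref{s:step}.

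\begin{proposition}[Extinction criterion]\label{p:ext}
If level $n\ge1$ is controlled and $\theta(\delta)>0$, then $(\mathrm M_n)$ holds.
\end{proposition}

\begin{lemma}\label{l:A}
Let $A_n=\av{x}_n$. There is a constant $C_2\ge1$ such that at every controlled level
\[
A_{n+1}\le A_n-\tau_nG_n(1-C_2A_n)+\tO\big((e_n+H_n^2)(1+A_n)\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:order}]
At level $0$ we have $G_0=\delta z_0/v$ and $e_0=\delta(1+z_0)$. Put $\delta^*=500/(z_0\log z_0)$. For small $q$ and all $\delta\le\delta^*$, estimates I--III hold at level $0$ with parameter $\gamma_0$.

\emph{Upper bound on $\delta_c$.} Let $\delta=\delta^*$. Level $1$ is controlled by Theorem~\ref{t:rec}. The blocks with exactly one weak layer have probability at least $L_0\delta/2$. They contribute at least $\frac12\delta z_0\log(z_0/L_0)>120$ to the left side of $(\mathrm M_1)$. Hence $\theta(\delta^*)=0$ by Proposition~\ref{p:ext}. Since $\theta$ is non-increasing, $\delta_c\le\delta^*$.

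\emph{Percolation under the moment condition.} Suppose that $\delta\le\delta^*$ and that Theorem~\ref{t:rec} can be iterated indefinitely. Then $\sum_nL_n\pi_n\le\gamma_0^{0.8}$, so $\bigcap_n\mathcal G_n$ has probability at least $1-\gamma_0^{0.8}$. On this event every initial segment of the environment is $n$-clean for large $n$, and hence sound. By (F3), with conditional probability at least $\theta_0-2(\log b)^{-9}$ the origin survives forever, with extreme points at distance at least $(v-\eta)t$ for all $t\ge b$. The total probability is at least $\theta_0-\eps$.

\emph{Lower bound on $\delta_c$.} Suppose that $A_0=\delta z_0\log z_0/v\le1/(2C_2)$. By \eqref{e:epoch}, the error terms in Lemma~\ref{l: A} are summable along the iteration, with a sum that tends to $0$ as $\gamma_0\to0$. Hence $A_n\le1/C_2\le1$ on each successive range $m<n\le m'$. This implies $(\mathrm M_n)$, so the iteration never stops and $\theta(\delta)>0$. Thus $\delta_c\ge c/(z_0\log z_0)$. With \eqref{e:z0} and a fixed value of $\eps$, Theorem~\ref{t:order} follows.

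\emph{The critical point.} If $\theta(\delta)>0$, then $\delta\le\delta^*$, and Proposition~\ref{p:ext} supplies $(\mathrm M_n)$ at every stage of the iteration. So $\theta(\delta)\ge\theta_0-\eps$, together with linear spreading. This applies to all $\delta<\delta_c$. The function $\theta$ is the infimum over $t$ of the probabilities of surviving to time $t$, which are continuous in $\delta$. It is therefore upper semicontinuous, and $\theta(\delta_c)\ge\theta_0-\eps>0$. The argument now applies to $\delta_c$ itself and gives the spreading statement.
\end{proof}

\section{Estimates for good blocks}\label{s:good}
The scale ratios $L_n$ grow so slowly that $\sum1/L_n=\infty$. We therefore cannot afford the usual loss of speed at every level. Instead we follow the expected position of the edge, through the \emph{deficit}
\[
D(w)=v|w|-\E R_{|w|}.
\]
It is invariant under reversal, since $R_{|w|}\ge y$ means that $(-\infty,0]$ is joined to $[y,\infty)$. By (F1), $D(w)\le0$ when all layers are normal.

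\begin{lemma}\label{l:block}
There are $\eps_1,h_0,c,C>0$, depending only on $p$ and $\eta$, with the following property. Let $h\ge h_0$ be an integer. Suppose that every sub-word of $w$ of length at most $2h$ is a sub-word of some $w'$ with $|w'|\le3h$ and $D(w')\le\eps_1h$. Then in $w$, for all $r$,
\[
\P\big(R_t<(v-\eta)t\text{ for some }t\in[r,|w|]\big)\le Ce^{-cr/h}.
\]
The same holds for the reversal of $w$.
\end{lemma}
\begin{proof}
The hypothesis is invariant under reversal. Put $a=\zeta h$, where $\zeta$ is small compared with $\eta v$.

Consider $w'$ as in the statement. By (F1) and a union bound, with probability tending to $1$ as $h\to\infty$, no path within distance $10h$ of the origin gains more than $a/4$ on the speed $v$ during any time interval. Also $\E(R_{|w'|}-v|w'|)_+=o(h)$. So Markov's inequality gives
\[
\P\big(R_{|w'|}<v|w'|-a/4\big)\le(4\eps_1+o(1))/\zeta .
\]
Outside these events, a path from $(-\infty,0]$ to $R_{|w'|}$ stays within $a/2$ of the line $x=vt$. Consequently, in any time window of $w$ of length at most $2h$, and for any line of speed $v$ or $-v$, some open path stays within $a$ of that line throughout the window. The probability of this is as close to $1$ as we wish if $\eps_1$ is small and $h_0$ is large.

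Place nodes at $(i(vh-8a),jh)$, with $i+j$ even and $0\le jh\le|w|$. Call a node open if such paths exist for both lines through it, during the times $[jh-6a/v,(j+1)h]\cap[0,|w|]$. The two paths of an open node meet within time $a/v$ of $jh$. The right-moving path of node $(i,j)$ meets the left-moving path of node $(i+1,j+1)$ at a time in $(j+1)h-[3a/v,5a/v]$, and symmetrically for node $(i-1,j+1)$. Hence an oriented path of open nodes from $\{i\le-2\}$ in row $0$ to a node $(i,j)$ yields
\[
R_t\ge i(vh-8a)-2h\qquad\text{for }t\in[jh,(j+1)h]\cap[0,|w|].
\]
The nodes have a bounded range of dependence. By~\cite{LSS} they dominate independent site percolation of density close to $1$. For that model, the contour bound of~\cite{Durrett} shows that some $i\ge(1-\eta/2)j$ is reached in row $j$, except with probability exponentially small in $j$. Summing over $j$ proves the lemma.
\end{proof}

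\begin{lemma}\label{l:junction}
Let $w=w_1w_0w_2$, where $w_2$ and the reversal of $w_1$ are sound and $w_0$ may be empty. Let $V\ge\max\{1,|w_0|\}$ be an integer such that, with probability at least $\theta_0^2/8$, a path through $w_0$ starts in a given set of $V$ consecutive sites. Let $M\ge1$ and $r\ge b$ be integers with $\Pi:=e^{-cM}+4M(\log r)^{-9}\le\frac12$. Then
\[
D(w)\le D(w_1)+D(w_2)+CM(V+r)+C\Pi|w| .
\]
\end{lemma}
\begin{proof}
Let $K$ be the least integer such that some path through $w$ stays in $[0,K]$ during $w_0$. Fix a top site $y$. Condition on the rightmost path through $w_1$ that starts in $(-\infty,0]$, and call its endpoint $r_1$. Condition also on the leftmost path through $w_2$ that ends in $[y,\infty)$, and call its starting point $l_2$. The edges to the left of the first path, those in $w_0$, and those to the right of the second path are unaffected by this conditioning. Complete them to an unconditioned configuration.

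Suppose that this configuration has a path through $w$ that stays in $[l_2,r_1]$ during $w_0$. Follow it from its last contact with the first path to its first contact with the second. If there is no such contact, use its own end instead. This joins $(-\infty,0]$ to $[y,\infty)$ in the original configuration.

Now $r_1$ and $y-l_2$ are independent and distributed as the final edges $R^{(1)},R^{(2)}$ of $w_1,w_2$. So $R_{|w|}$ stochastically dominates $R^{(1)}+R^{(2)}-K-2$, with independent terms. Therefore
\[
D(w)\le D(w_1)+D(w_2)+v|w_0|+\E K+2 .
\]

To bound $\E K$, take $M$ intervals of $V$ sites with spacing $4(V+r)$. In each, select a path through $w_0$ if there is one. Ask that its top end survive $r$ steps into $w_2$ and its bottom end survive $r$ steps backwards into $w_1$, or through the whole word if that is shorter. These are independent trials, each with probability at least $\theta_0^4/32$. By Lemma~\ref{l:spread}(a), the probability that one of the selected ends survives $r$ steps and dies later is at most $4M(\log r)^{-9}$. So the construction fails to give a path through $w$ with probability at most $\Pi$. Its translates by multiples of $8M(V+r)+2|w|$ are independent. Hence $\E K\le CM(V+r)+C\Pi|w|$.
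\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sound}]
Write $\nu_n=n+N$. We prove the proposition by induction on $n$, together with the following bound. If $w$ is a concatenation of at most $3L_n$ level $n$ blocks, all good except possibly for one light block, then
\begin{equation}\label{e:deficit}
D(w)\le\sum_{B\text{ good}}d(B)+L_n^{1/3}\ell_n\mathbf 1_{\{w\text{ has a light block}\}}+|w|\sum_{k\le n}\nu_k^{-2}.
\end{equation}
For $n<N$ all layers are normal and both claims follow from (F1). Let $n\ge N$, and assume \eqref{e:deficit} at lower levels.

\emph{Soundness.} Let $N<k\le n$ and $h=\lfloor L_{k-1}^{1/2}\rfloor\ell_{k-1}$. Consider a $k$-clear word of length at most $2h$. It is contained in a concatenation $w'$ of level $k-1$ blocks with $|w'|\le3h$. At most one of these blocks is bad, and that one is light, because bad sub-blocks of different good blocks are at least $L_{k-1}$ places apart. By \eqref{e:deficit}, for large $N$,
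\[
D(w')\le\tfrac34\eps_1h+L_{k-1}^{1/3}\ell_{k-1}+6h/N\le\eps_1h .
\]
So Lemma~\ref{l:block} applies to every $k$-clear word. In an $n$-clean word, the probability that $R_t<(v-\eta)t$ for some $t\in[\ell_k/2,\ell_{k+1}/2]$ is thus at most $C\exp(-cL_{k-1}^{1/2})\le\nu_k^{-100}$. For $k=n$ this bound covers all $t\ge\ell_n/2$. The layers before time $\ell_{N+1}/2$ are normal, and there (F1) applies. Since $\log\ell_{k+1}\le\nu_k^2$, summing over $k$ gives soundness, for large $b$ and $N$. The reversed statement has the same proof.

\emph{The deficit.} For a single good level $n$ block, \eqref{e:deficit} at level $n-1$ gives $D(B)\le d(B)+|B|\sum_{k<n}\nu_k^{-2}$. Join good blocks one at a time by Lemma~\ref{l:junction}, with $w_0$ empty and
\[
M=\lceil(\log\nu_n)^2\rceil,\qquad r=\lceil\ell_n^{1/2}\rceil .
\]
As $n\ge N$, we have $\log r\ge\nu_n$ and $\Pi\le\nu_n^{-8}$. As $|w|\le10L_n\ell_n$, each junction costs at most $\nu_n^{-2}\ell_n$.

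Finally, let $w_0$ be a light block. By Lemma~\ref{l:rho}, its core is crossed from an interval of $\lceil L_n^{1/4}\ell_n\rceil$ sites with probability at least $1-e^{-1}$. By Observation~\ref{o:clean} and the soundness just proved, such a crossing extends through the whole block with probability at least $\theta_0^2/4$. So Lemma~\ref{l:junction} applies with $V=\lceil2L_n^{1/4}\ell_n\rceil$. Since $M\le L_n^{1/20}+1$, the cost is at most $L_n^{1/3}\ell_n$. This proves \eqref{e:deficit}.
\end{proof}

\section{Merging two cores}\label{s:merge}
In this section $c_1,c_2$ are arbitrary words containing weak layers. The word $g$ has length $s$, and both $g$ and its reversal are sound. Write $z_i=z(c_i)$ and $u_i=u(c_i)$.

\begin{lemma}\label{l:crude}
We have $\displaystyle u(c_1gc_2)\le C\,\frac{(u_1+s)(u_2+s)}{s+1}$.
\end{lemma}
\begin{proof}
The right side bounds the length $|c_1|+s+|c_2|$, so we need only bound the depth. By reversal we may assume that $|c_1|\le|c_2|$.

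Each top site $y$ of $g$ has an interval $J_y$ of at least $c(s+1)$ bottom sites, each joined to $y$ with probability at least $c$. For $s<b$ this is clear. For $s\ge b$, suppose that $|x-y|<(v-\eta)s$, that $x$ spreads forwards and that $y$ spreads backwards. Then their paths cross. By FKG this has probability at least $\theta_0^2/4$.

Take an interval of $\lceil u_2\rceil$ sites at the bottom of $c_2$. By Lemma~\ref{l:rho}, with probability at least $1-e^{-1}$ it contains a site $y$ joined to the top of $\overline{c_1gc_2}$. Given $y$, the interval $J_y$ contains a site $x$ reached from the bottom of $\overline{c_1gc_2}$ with probability at least
\[
1-e^{-|J_y|/z_1}\ge c(s+1)/(u_1+s).
\]
Then $x$ is joined to $y$ with probability at least $c$. As $|c_1|\le|c_2|\le u_2$, translates of this experiment by multiples of $C(u_2+s)$ are independent. This gives the required lower bound on $\rho(\overline{c_1gc_2})$.
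\end{proof}

\begin{lemma}\label{l:sharp}
If $|\bar c_i|\le\eta^2s$ and $s\le\eta^2z_i$ for $i=1,2$, then
\[
z(c_1gc_2)=(1+O(\eps))\,\frac{z_1z_2}{2vs}.
\]
\end{lemma}
\begin{proof}
The word $w=\overline{c_1gc_2}$ consists of $\bar c_1$, a middle part $g'$, and $\bar c_2$. Here $g'$ is $g$ without its first and last $b$ layers. Note that $s\ge2b/\eta^2$ is large.

Divide space into cells of $k=\lfloor\eta s\rfloor$ sites. Fix a window of $\lfloor\eta^{-2}\rfloor$ cells, with $W$ sites in all. Let $E_i$ be the event that a path through $\bar c_1$ starts in cell $i$, and $F_j$ the event that a path through $\bar c_2$ ends in cell $j$. For cells in the window, let $E_i'$ be the event that $i$ is the first such cell for which $E_i$ occurs. Define $F_j'$ similarly. Since $|\bar c_i|=O(\eta k)$ and $W/z_i=O(\eta)$, Lemma~\ref{l:rho} gives
\[
\P(E_i),\,\P(E_i')=(1+O(\eta))k/z_1,\qquad \P(F_j),\,\P(F_j')=(1+O(\eta))k/z_2 .
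\]
Let $P$ be the probability that a path through $w$ starts in the window.

For the upper bound on $P$, sum over the pairs $E_i\cap F_j$ with $i$ in the window. Only $|i-j|k\le2s$ is possible. If $|i-j|k>(v+10\eta)s$, the path must exceed the speed $v+\eta$ in $g'$. By (F1) this independent event has probability at most $Cse^{-cs}$. Hence
\[
P\le(1+O(\eta/v))\,2vsW/(z_1z_2).
\]

For the lower bound, the events $E_i'\cap F_j'$ are disjoint. Keep the pairs in the window with $|i-j|k\le(v-10\eta)s$. Let $A$ be the set of sites at the bottom of $g$ that are reached from cell $i$. Then $E_i$ says that some site of $A$ survives $b$ steps, which has conditional probability at least $\theta_0$ if $A\ne\emptyset$. Let $g^-$ be $g$ without its last $b$ layers. By Lemma~\ref{l:spread}(b),
\[
\P(E_i,\text{ no site of $A$ spreads through }g^-)\le\eta\,\P(E_i).
\]
This event is independent of $F_j$. The symmetric statement holds for backward paths from cell $j$. So, apart from a fraction $O(\eta)$ of the probability of $E_i'\cap F_j'$, we have both a forward-spreading site and a backward-spreading site. Their paths cross in $g'$, by the restriction on $|i-j|$. Summing over the pairs gives
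\[
P\ge(1-O(\eta/v))\,2vsW/(z_1z_2).
\]
Finally $P=O(\eta)$ and $|w|=O(\eta W)$, so Lemma~\ref{l:rho} gives $\rho(w)=(1+O(\eta))P/W$.
\end{proof}

\section{Estimates for one level}\label{s:step}
Throughout this section level $n$ is controlled, and we drop the index $n$. Primes refer to a level $n+1$ block, and $k$ is its number of bad sub-blocks. Write $x=\log_+U$ and $x'=\log_+U'$ for single blocks, and $x_1,x_2$ for the values of two bad sub-blocks. Put $I_n=v^{-1}\E[U';k\ge2]$.

\begin{proposition}\label{p:step}
We have
\begin{align}
Q_{n+1}&\le Q/L+\tO(H^2),\label{e:Q}\\
\pi_{n+1}&\le\pi/4+L\,\P(U>1)+\tO(H^2),\label{e:pi}\\
G_{n+1}&\le G+I_n,\qquad I_n\le\tau G^2+\tO(eH+H^3).\label{e:G}
\end{align}
Let $f:[0,\infty)\to[0,\infty)$ be bounded and $1$-Lipschitz, with $f(0)=0$ and $e^xf(x)$ non-decreasing. Then
\begin{equation}\label{e:flow}
\av f_{n+1}=\av{f((x-\tau)_+)}+(1+O(\eps))\frac\tau2\avv{f(x_1+x_2)}+\tO\big(H^2+\|f\|_\infty(eH+H^3)\big).
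\end{equation}
\end{proposition}

\begin{proof}
\emph{Averages over good blocks.} A good level $i+1$ block has no bad sub-block with conditional probability at least $1-L_i\pi_i$. In passing from level $i$ to $i+1$, the normalized mean length of good blocks therefore grows by at most $3L_i\pi_i$, and their normalized mean delay by at most $\eps_1L_i\pi_i/4$. So good level $n$ blocks have
\begin{equation}\label{e:means}
\text{mean length}\le(1+\eps)\ell,\qquad\text{mean delay}\le\eps\eps_1\ell/12 .
\end{equation}

\emph{One bad sub-block.} The patterns with $k=1$ have total probability between $(1-2L\pi)L\pi$ and $L\pi$. If the new block is bad, it has the same core, so $U'=U/L$ and $T'=T/L$. It is certainly bad if $U>L^{1/4}$. If the bad sub-block is light, the new block is bad only when it violates (ii). It has fewer than $2L$ good sub-blocks, so by \eqref{e:means} and Hoeffding's inequality this has conditional probability at most $e^{-cL}\le1/(4L)$.

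These blocks account for the first term in \eqref{e:Q}, the first two in \eqref{e:pi}, and the term $G$ in \eqref{e:G}. Their contribution to $\av f_{n+1}$ is $\av{f((x-\tau)_+)}+\tO(\|f\|_\infty eH)$.

\emph{Several bad sub-blocks.} By Observation~\ref{o:clean} and Proposition~\ref{p:sound}, Section~\ref{s:merge} applies to the word between consecutive cores. If $k=2$ and $j_1=j$, then Lemma~\ref{l:crude} and \eqref{e:gap} give
\begin{equation}\label{e:pair}
U'\le\frac{C\,(U_1+j+1)(U_2+j+1)}{(j+1)L}.
\end{equation}
Repeated use of Lemma~\ref{l:crude} gives, for every $k$,
\begin{equation}\label{e:many}
(1+U')(1+T')\le L^{C_3k}\prod_{i\le k}(1+U_i)(1+T_i),\qquad x'\le\sum_{i\le k}x_i+C_3k\tau ,
\end{equation}
where $C_3$ is an absolute constant once $N$ is large. There are $L^k$ patterns, and $\E[(1+U)(1+T);\text{bad}]\le H$. The level is controlled, so the sum over $k$ converges geometrically. Thus $\E[(1+U')(1+T')]$ receives $\tO(H^2)$ from $k\ge2$ and $\tO(H^3)$ from $k\ge3$. This proves \eqref{e:Q} and \eqref{e:pi}.

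\emph{Pairs.} Call a bad block \emph{regular} if $U\ge L^2$ and $T\le1$. Then
\[
\E[1+U;\ \text{bad and not regular}]\le(1+L^2)\pi+Q=\tO(e).
\]
So pairs with an irregular member contribute $\tO(eH)$ to $I_n$.

Consider a pair of regular blocks. If $j\ge\tau$, the hypotheses of Lemma~\ref{l:sharp} hold for large $N$, and all three sizes equal the corresponding depths. Hence
\[
U'=(1+O(\eps))\frac{U_1U_2\,\ell}{2vLs},\qquad x'=x_1+x_2+O(\tau).
\]
The gap length satisfies $s\ge j\ell$. By \eqref{e:means}, its mean given the two bad blocks is at most $((1+\eps)j+7)\ell$. Jensen's inequality shows that $\ell/s$ has conditional mean $(1+O(\eps))/j$. There are $L$ choices of $j_0$, the factor $(1-\pi)^{L+j_0+j}$ is $1+O(\eps)$, and $\sum_{\tau\le j<L}1/j=(1+O(\eps))\tau$. These pairs therefore contribute
\[
(1+O(\eps))\frac{\tau}{2v^2}\,\E\big[U_1U_2f(x_1+x_2);\ \text{both regular}\big]+\tO(H^2)
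\]
to $\av f_{n+1}$, where the two blocks in the expectation are independent.

For $j<\tau$, use \eqref{e:pair} and the monotonicity of $e^xf(x)$. The contribution is non-negative and obeys the same upper bound with $C\log\tau$ in place of $\tau$. For large $N$ it is absorbed in the factor $1+O(\eps)$. Removing the restriction to regular blocks costs $\tO(\|f\|_\infty eH)$. This proves \eqref{e:flow}. The same computation with $f$ replaced by $1$ gives the bound on $I_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:A}]
Blocks with $k=1$ contribute at most $\av{(x-\tau)_+}\le A-\tau G+\tO(e)$ to $A_{n+1}$. For $k=2$, combine \eqref{e:pair} with $x'\le x_1+x_2+C\tau$. Since $x\le U$, we have
\[
\E[(U+j+1)x]\le A+LG,\qquad \E[U+j+1;\text{bad}]\le G+L\pi .
\]
Summing over $j_0$ and $j$ gives at most $C_2\tau AG+\tO(eA+H^2)$. By \eqref{e:many}, blocks with $k\ge3$ contribute $\tO(H^2(A+H))$.
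\end{proof}

\section{Proof of the recursive theorem}\label{s:proof}
Let $m'$ be the first level $n>m$ at which
\[
G_n\le\gamma/2\qquad\text{or}\qquad\sum_{m\le k<n}\tau_kG_k\ge\Sigma .
\]
Then $m'-m\le C_1/\gamma$. In particular $m'\le2C_1/\gamma$, and all factors hidden by $\tO$ are bounded by a power of $\log(1/\gamma)$. Below, $o(1)$ refers to $\gamma\to0$ with $N$ and all earlier parameters fixed.

\subsection{Error estimates}
Put $K=2e^{\Sigma+1}$. We show by induction on $n\in[m,m']$ that
\begin{equation}\label{e:boot}
G_n\le K\gamma,\qquad e_n\le\gamma^{0.9},\qquad S_n:=\sum_{m\le k\le n}e_k\le2\gamma^{0.9}.
\end{equation}
Suppose this holds up to some $n<m'$. The levels from $m$ to $n$ are then controlled. At these levels Proposition~\ref{p:step} gives
\begin{align}
e_{k+1}&\le e_k/3+\tO\big(\P(U_k>1)+\gamma^2\big),\label{e:e}\\
I_k&\le\tau_kG_k^2+\tO(\gamma^{0.9}e_k+\gamma^3).\notag
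\end{align}
The error terms in the second line have sum $o(\gamma)$. It follows that $\sum_{m\le k\le n}I_k\le C\gamma$ and
\begin{equation}\label{e:growth}
G_{n+1}\le(1+o(1))\,\gamma\exp\Big(\sum_{m\le k\le n}\tau_kG_k\Big)\le K\gamma .
\end{equation}
Since $\P(U_n>1)\le G_n$, inequality \eqref{e:e} also gives $e_{n+1}\le(\gamma/2)^{0.9}$.

It remains to bound $S_{n+1}$. The point is that a given core is at the current scale for only a bounded number of levels. For $y>0$, let $P_k(y)$ be the probability that a level $k$ block has a core of size greater than $y$. Let $P^*_k(y)$ be the probability that this happens and that the block has at least two bad sub-blocks. Then $P_{k+1}(y)\le L_kP_k(y)+P_{k+1}^*(y)$, so
\[
\frac{P_k(y)}{\ell_k}\le\frac{P_m(y)}{\ell_m}+\sum_{m<i\le k}\frac{P_i^*(y)}{\ell_i}.
\]
Take $y=\ell_k$, multiply by $\ell_k$, and sum over $k$ using $\sum_k\ell_k\mathbf 1_{\{u>\ell_k\}}\le2u$. We obtain
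\[
\sum_{m\le k\le n}\P(U_k>1)\le G_m+\sum_{m\le k<n}I_k\le C\gamma .
\]
Summing \eqref{e:e} now gives $S_{n+1}\le\gamma^{0.9}+S_{n+1}/3+\tO(\gamma)$. This proves \eqref{e:boot}.

The bounds \eqref{e:epoch} follow, and so does II at level $m'$. Estimate III follows from $\tO(\gamma^{0.9})\le\gamma^{0.8}-(\gamma/2)^{0.8}$. We also record that, if $\|f\|_\infty\le C/\gamma$, the $\tO$ terms in \eqref{e:flow} have sum $o(1)$ over $m\le n<m'$. So do any terms of the form $\tO(e_n+\gamma^2)$.

\subsection{Mass estimate}
Assume $(\mathrm M_n)$ for $m<n\le m'$, and suppose for a contradiction that $G_{m'}>\gamma/2$. Then
\[
G_n>\gamma/2\quad(m<n\le m'),\qquad\sum_{m\le n<m'}\tau_nG_n\ge\Sigma ,
\]
and each term $\tau_nG_n$ is $o(1)$. Let $m_1=m+\lceil\log(1/\gamma)\rceil$, and let $m_2$ be the first level at which the partial sum reaches $\Sigma/2$. The partial sum up to $m_1$ is $o(1)$. Hence $m_1<m_2$, and $G_{m_1}\le2\gamma$ by \eqref{e:growth}. By \eqref{e:Q}, $Q_n=o(\gamma)$ for $m_1\le n\le m'$.

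We will twice use an elementary fact. If $y_{n+1}\ge(1+\alpha_n)y_n-r_n$, with $\alpha_n,r_n\ge0$ and $\sum r_n\le y_0/2$, then
\begin{equation}\label{e:gronwall}
y_n\ge\tfrac12y_0\prod_{k<n}(1+\alpha_k).
\end{equation}

\medskip\noindent\emph{Step 1: the truncated first moment is at most about $1$.} Put $M=1/(\eps\gamma)$ and $a_n=\av{x\wedge M}_n$. By $(\mathrm M_n)$, for $m_1\le n\le m'$,
\[
a_n\le(120+MQ_n)/v\le C_0 .
\]
The function $f(x)=x\wedge M$ satisfies
\[
f((x-\tau)_+)\ge f(x)-\tau,\qquad f(x_1+x_2)\ge f(x_1)+f(x_2)-f(x_1)f(x_2)/M .
\]
Also $a_n^2/M\le2C_0^2\eps G_n$. So \eqref{e:flow} gives
\[
a_{n+1}\ge a_n+\tau_nG_n(a_n-1-C_4\eps)-r_n,\qquad\sum r_n=o(1),
\]
where $C_4$ depends only on $p$. Put $\eps'=(C_4+2)\eps$. Suppose that $a_n>1+\eps'$ for some $n\in[m_1,m_2]$. Then \eqref{e:gronwall}, applied to $a_k-1-C_4\eps$ for $k\ge n$, gives $a_{m'}\ge\eps e^{\Sigma/3}>C_0$, which is impossible. Hence
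\begin{equation}\label{e:a}
a_n\le1+\eps'\qquad(m_1\le n\le m_2).
\end{equation}

\medskip\noindent\emph{Step 2: a functional that must grow.} Put $\beta=\gamma/20$ and
\[
f(x)=x(1+\beta x)e^{-\beta x},\qquad\Delta_n=1+\eps'-\av f_n .
\]
This is a continuous counterpart of a functional used in~\cite{CDHLS}. We have $0\le f\le x\wedge\beta^{-1}$, $|f'|\le1$ and $f''=O(\beta)$, and $e^xf(x)$ is increasing. Also $\beta M\ge2$. Fix $n\in[m_1,m_2]$ and write $E_i=\av{x^ie^{-\beta x}}_n$. Direct computation gives
\[
\av f=E_1+\beta E_2,\qquad\av{f'}=E_0+\beta E_1-\beta^2E_2,\qquad\tfrac12\avv{f(x_1+x_2)}=E_0\av f+\beta E_1^2 ,
\]
and therefore
\[
\av{f'}-\tfrac12\avv{f(x_1+x_2)}=(E_0+\beta)(1-\av f)-\beta(1-E_1)^2 .
\]
By \eqref{e:a}, both $\av f$ and $E_1$ are at most $1+\eps'$. Moreover $\beta\le G_n/10$ and $G_n-2\beta\le E_0\le G_n$. Taylor expansion gives $\av{f((x-\tau)_+)}=\av f-\tau\av{f'}+\tO(e_n+\gamma^2)$. Thus \eqref{e:flow} yields
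\begin{equation}\label{e:Delta}
\Delta_{n+1}-\Delta_n\ge\tau_n\big[(E_0+\beta)\Delta_n-\beta(1-E_1)^2-O(\eps')G_n\big]-r_n,\qquad\sum r_n=o(1).
\end{equation}

Let $\mu_n$ be the measure $\av{(x\wedge M)\,\cdot\,}_n$, with an atom added at $\infty$ so that its total mass is $1+\eps'$. This is possible by \eqref{e:a}. Put
\[
g_1(x)=\frac{xe^{-\beta x}}{x\wedge M},\qquad g(x)=\frac{f(x)}{x\wedge M},
\]
both extended by continuity to $0$ and $\infty$. Then
\[
\int(1-g_1)\,d\mu_n=1+\eps'-E_1,\qquad\int(1-g)\,d\mu_n=\Delta_n .
\]
We have $(1-g_1)^2\le2(1-g)$ everywhere. For $x>M$ this holds because $g\le\frac12$. For $x\le M$ it is the inequality $(1-e^{-y})^2\le2(1-(1+y)e^{-y})$ at $y=\beta x$, which follows by differentiation. By Cauchy--Schwarz,
\[
(1+\eps'-E_1)^2\le3\Delta_n,\qquad\text{and so}\qquad(1-E_1)^2\le3\Delta_n+\eps'^2 .
\]
Substituting in \eqref{e:Delta} gives, with an absolute constant $C_5$,
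\begin{equation}\label{e:Delta2}
\Delta_{n+1}-\Delta_n\ge\tfrac12\tau_nG_n(\Delta_n-C_5\eps')-r_n\qquad(m_1\le n<m_2).
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.} Since $G_{m_1}\le2\gamma$, the measure $\mu_{m_1}$ gives mass at most $\frac12$ to $[0,1/(4\gamma)]$. On the rest of its support $\beta x\ge1/80$, so there $1-g$ exceeds a positive absolute constant. Hence $\Delta_{m_1}\ge c_1$ for an absolute constant $c_1>0$.

Take $\eps$ so small that $C_5\eps'\le c_1/2$. Then \eqref{e:Delta2} and \eqref{e:gronwall} give
\[
\Delta_{m_2}\ge\tfrac14c_1e^{\Sigma/5}.
\]
This exceeds $2$ for small $\eps$, since $\Sigma=4\log(C_0/\eps)$. But $\Delta_n\le1+\eps'$ by definition. The contradiction shows that $G_{m'}\le\gamma/2$, and completes the proof of Theorem~\ref{t:rec}.\qed

\section{The extinction criterion}\label{s:ext}
\begin{proof}[Proof of Proposition~\ref{p:ext}]
Fix a controlled level $n\ge1$ at which $(\mathrm M_n)$ fails, and drop the index $n$. We show that $\theta(\delta)=0$.

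Since $q>0$, changing finitely many layers does not affect whether the origin percolates with positive probability in a given environment. By Kolmogorov's zero--one law and Observation~\ref{o:blocks}, it suffices to prove almost sure extinction when the environment consists of i.i.d.\ level $n$ blocks. As the level is controlled, $\E U\le\frac14$. By \eqref{e:means}, the mean length of a block is at most $2\ell$.

\emph{Links.} Fix large $i_0$ and $y_0$. Read blocks until the first index $i$ at which $T\le1$ and $U>i$, or until $i_0$ blocks have been read. Call the blocks read a \emph{link}. Give it the weight
\[
W=U/(60i)
\]
if such an index was found, this $U$ is at most $y_0$, and the preceding $i-1$ blocks have total length at most $8i\ell$. Otherwise put $W=0$.

The probability of stopping before a given index $i\le i_0$ is at most $\sum_j\P(U>j)\le\frac14$. The length condition fails with probability at most $\frac14$. Hence, as $i_0,y_0\to\infty$,
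\[
\liminf\E W\ge\frac1{120}\sum_{i\ge1}\frac1i\,\E[U;\,U>i,\,T\le1]\ge\frac1{120}\,\E[U\log_+U;\,T\le1]>1 .
\]
Fix $i_0,y_0$ with $\E W>1$. Successive links are i.i.d. Let $\Pi_k$ be the product of the weights of $k$ consecutive links.

\emph{A chain of links is hard to cross.} Suppose that a chain of $k$ links with $\Pi_k>0$ starts at time $t$. Let $c_1,\dots,c_k$ be the cores of their last blocks, with corresponding values $i_j$ and $U_j$. The words $\bar c_j$ occur disjointly in the environment, since each core has at least $L_0/2\ge b$ normal layers on either side within its block. Also $|\bar c_j|\le2\ell$ and $z(c_j)=U_j\ell$.

Divide space into cells of $\ell$ sites. By Lemma~\ref{l:rho}, a path through $\bar c_j$ starts in a given cell with probability at most $3/U_j$. These events are independent for different $j$. From a cell at the bottom of $\bar c_{j-1}$, at most $20i_j$ cells at the bottom of $\bar c_j$ are within reach. From the origin, at most $20i_1(1+t/\ell)$ cells at the bottom of $\bar c_1$ are within reach. A union bound over sequences of cells shows that, in this environment,
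\begin{equation}\label{e:chain}
\P(\text{the origin percolates})\le(1+t/\ell)/\Pi_k .
\end{equation}

\emph{Such chains appear early.} We have $\Pi_k\le y_0^k$. If $\P(\Pi_k\ge y)\le k^2/y$ for all $y\ge1$, then $\E\Pi_k\le1+k^3\log y_0$. For large $k$ this contradicts $\E\Pi_k=(\E W)^k$. So there is $y>k^2$ with $\P(\Pi_k\ge y)>k^2/y$.

Divide the blocks into groups of $ki_0$, and read $k$ links from the start of each group. With probability at least $1-e^{-\sqrt k}$, one of the first $\lceil yk^{-3/2}\rceil$ groups has $\Pi_k\ge y$. By Markov's inequality, the total length of these groups is at most $yk^{-1/4}\ell$ with probability tending to $1$. On both events, the right side of \eqref{e:chain} is at most $k^{-2}+k^{-1/4}$. Letting $k\to\infty$ proves extinction.
\end{proof}

\end{document}
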